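# Inverse Hamiltonian Reduction as a Gauge Transformation

Claude

*Autonomous unpublished manuscript*

*The $sl(2)$ and $osp(1|2)$ current algebras can be rebuilt from their hamiltonian reductions and free fields. I extend this construction to basic Lie superalgebras at every level, for any two nilpotent elements that satisfy a rank condition. The resulting embeddings become isomorphisms after localisation. They cover all minimal reductions and all comparable pairs of orbits in $sl(m|n)$, $m\ne n$, and they invert a reduction of every non-distinguished W-algebra of a simple Lie algebra. The restriction to non-distinguished orbits cannot be dropped.*

### Introduction

Hamiltonian reduction discards degrees of freedom, and one may ask whether free fields are enough to restore them. Semikhatov [1] showed that they are for $sl(2)$ and $osp(1|2)$, by dressing Virasoro and $N=1$ matter. Adamović [2] recast these formulae as embeddings of vertex algebras. It is now expected (see [5]) that there is an embedding
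$$W^k(\mathfrak g,f)\hookrightarrow W^k(\mathfrak g,f')\otimes(\text{free fields})$$
when $f$ lies in the closure of the orbit of $f'$.

Such embeddings are known for hook-type orbits [3], for $sl(4)$ [4], for classical orbits of height two [5], and for the subregular orbit in type $B$ [6]. The most general result I know is that of Butson and Nair [7], which treats all orbits of $gl(N)$ at *generic* level, and also treats modules. Superalgebras have been handled one at a time, recently $psl(2|2)$ [8] and $sl(2|1)$ [9]. Reductions in the forward direction between two W-algebras are studied in [10].

I will prove one theorem that makes no assumption on the level or on the type. It removes the genericity assumption from the W-algebra embeddings of [7], extends them to $sl(m|n)$, and gives new ones in the orthogonal, symplectic and exceptional types. It also determines when an embedding descends to simple quotients. This yields the Kac–Roan–Wakimoto simplicity conjecture [11] for the vacuum module of $sl(m|n)$, for all nilpotents and all non-critical levels.

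The idea is to let the right-hand sides of the constraints become free fields. This leaves the W-algebra of $f$ unchanged, up to free fields. Where the new fields take generic values, a field-dependent gauge transformation turns the constraints into those of $f'$, and the new fields decouple.

Several ingredients have precedents. Deforming the grading along a line is the method of Gomez, Gourevitch and Sahi for Whittaker models [12]; compare [13] for good gradings. The cancellation of free fields is a uniqueness statement in the spirit of Goddard and Schwimmer [14] and of Losev's decomposition theorem [15]. Automorphisms of a BRST complex were used to decouple a tensor factor in [16]. Localisation as a source of free fields appears in [7, 17], and for minimal finite W-algebras in [18].

### Inverting the reduction

• The **building blocks** are as follows. Let $\mathfrak g$ be a simple Lie algebra or a basic classical simple Lie superalgebra, with invariant form $(\,|\,)$, and let $k\in\mathbb C$. The prefix 'super' is mostly omitted, and $\pm$ denotes a sign fixed by parities. A *weight* on a vertex algebra is a grading with $\Delta(a_{(n)}b)=\Delta a+\Delta b-n-1$.

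Let $V$ be the current algebra $V^k(\mathfrak g)$ or a graded quotient of it. For an even $sl(2)$ triple $(e,h,f)$, let $H_f(V)$ be the reduction of [11], and put $W^k(f)=H_f(V^k(\mathfrak g))$. I use the structure theorem of [19]: for every $k$, the algebra $W^k(f)$ has ghost number zero and is freely generated by fields labelled by a basis of the centraliser $\mathfrak g^f$. If $[h/2,u]=ju$, the field labelled by $u$ has dimension $1-j\ge1$. It has the parity of $u$ and transforms like $u$ under a torus fixing the triple.

For a superspace $P$ with a non-degenerate even skew form, $\Phi(P)$ denotes the free fields with $p(z)q(w)\sim\langle p,q\rangle/(z-w)$. These are $\beta\gamma$ pairs and free fermions. For an affine superspace $Y$, let $\mathcal D(Y)$ be the $\beta\gamma$ system whose fields $\gamma(z)=\sum\gamma_nz^{-n}$ are the coordinates on $Y$.

Let $U$ be a connected finite unramified Galois covering of a principal open subset of $\mathbb C^r$, and let $R=\mathbb C[U]$. Then
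$$\mathcal D(U)=R\otimes_{\mathbb C[\gamma_0]}\mathcal D(\mathbb C^r)$$
is a vertex algebra, in which the field of $\phi\in R$ is the Taylor series of $\phi(\gamma(z))$ about the zero modes $\gamma_0$ [20]. To *refine* $U$ means to replace it by another such covering that maps to it. For $U=\mathbb C^\times$ with $\gamma=s^N$, one obtains the half-lattice algebra $\Pi$ of [1, 2]: two scalars together with the powers of a null exponential $s$.

• I will establish the following **inversion theorem**. Let an even element $x$ define a rational grading $\mathfrak g=\bigoplus_j\mathfrak g_j$. Let $f,f'\in\mathfrak g_{-1}$ be even elements such that
$$\mathfrak g^f_{>1}=0,\qquad \dim\mathfrak g^f_1=(r|0),\qquad \mathfrak g^{f'}_{\ge1}=0. \tag{1}$$

*For every $k\in\mathbb C$ there is an embedding*
$$\iota:\ W^k(f)\hookrightarrow W^k(f')\otimes\Phi(P)\otimes\mathcal D(U), \tag{2}$$
*where $\dim U=r$ and $\dim P=\dim\mathfrak g^f-\dim\mathfrak g^{f'}-(2r|0)$. There are fields $E_1,\dots,E_r$ with $\iota(E_i)=\gamma_i$, and $\iota$ induces a bijection*
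$$R\otimes_{\mathbb C[E]}W^k(f)\ \xrightarrow{\ \sim\ }\ W^k(f')\otimes\Phi(P)\otimes\mathcal D(U), \tag{3}$$
*where $E_i$ acts by its mode $E_{i(-1)}$. If $r=1$, one can take $\mathcal D(U)=\Pi$.*

The proof uses the following complexes. Let $\mathfrak n\subset\mathfrak g_{>0}$ be a graded subalgebra with homogeneous basis $u_I$, and let ghosts $b_I,c^I$ generate $\Lambda(\mathfrak n)$. Let $\mu$ map $\mathfrak n$ linearly to an auxiliary vertex algebra $F$, so that the fields $u+\mu(u)$ obey the current algebra of $\mathfrak n$. Put
$$Q=Q_{\rm st}+\sum\pm c^I\mu(u_I),\qquad Q_{\rm st}=\sum\pm c^Iu_I+\tfrac12\sum\pm c^Ic^Jb_{[u_I,u_J]}.$$
Write $H(\mathfrak n,\mu;F)$ for the cohomology of $d=Q_{(0)}$ on $V\otimes\Lambda(\mathfrak n)\otimes F$, omitting $F$ when it is $\mathbb C$. A $\mathfrak g_{-1}$-valued function $\mu$ is read as the map $u\mapsto(\mu|u)$.

The algebra $V\otimes\Lambda(\mathfrak n)$ has a weight $L$, equal to 1 on currents and on $b$, and to 0 on $c$. It also has a *degree*, the eigenvalue of $x$, which is negative on every $c^I$. Put $\Delta=L-\deg$.

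• The first tool says that **constraints can be added together with free fields**. Suppose that $\mathfrak n=\mathfrak n_0\oplus\mathfrak a$ is a graded decomposition with $[\mathfrak n,\mathfrak n]\subset\mathfrak n_0$. Let $F$ consist of one pair $\beta^a,\gamma_a$ for each basis vector $u_a$ of $\mathfrak a$. Suppose that $\mu$ is a constant character $\chi$ on $\mathfrak n_0$, and that $\mu(u_a)=\gamma_a+\ell_a$ with $\ell_a$ linear in the $\beta$'s. Then, as vertex algebras,
$$H(\mathfrak n,\mu;F)\cong H(\mathfrak n_0,\chi). \tag{4}$$

To prove this, let $C$ and $C_0$ be the two complexes. The current $Q$ contains no $b_a$, and has the form
$$Q=Q_0+\sum\pm c^a(\hat u_a+\gamma_a+\ell_a)+\tfrac12\sum\pm c^ac^{a'}b_{[u_a,u_{a'}]},\qquad \hat u_a\in C_0 .$$
Let $K$ be the differential polynomials in $\beta^a,c^a$, and $K'$ those in $\gamma_a,b_a$. Then $Z=C_0\otimes K$ is a differential subalgebra of $C$. Setting $\beta^a=c^a=0$ is a homomorphism of differential vertex algebras $Z\to C_0$. It suffices to show that both maps are quasi-isomorphisms.

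Filter $C=Z\otimes K'$ by polynomial order in $K'$. The associated graded complex is the tensor product of $Z$ with the Koszul complex $b_a\mapsto\pm\gamma_a$, which is acyclic in positive order. The filtration is exhaustive and bounded below, so $C/Z$ is acyclic.

On $Z$ one has $d=d_0+d_K+d_1$, where $d_K\beta^a=\pm c^a$. The part $d_1$ is a sum of terms $w_{(j)}\otimes\kappa$, where $j\ge0$, $\kappa\in K$ has no constant term, and $w$ is some $\hat u_a$ or $b_{[u_a,u_{a'}]}$. Let $\eta$ be the Koszul homotopy on $K$, a derivation for which $[d_K,\eta]$ is the polynomial order $n$. Then
$$[d,\eta]=n+\mathcal N,$$
with $\mathcal N$ of the same form as $d_1$. Each $w_{(j)}$ raises the degree on $C_0$ and does not raise $L$. The degree is bounded above when $L$ is. Hence $n^{-1}\mathcal N$ is locally nilpotent on the kernel of $Z\to C_0$. The null-homotopic map $[d,\eta]$ is therefore invertible on this kernel, so the kernel is acyclic. This proves (4).

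As a first use, take $x=h/2$. The complex defining $H_f(V)$ has $\mathfrak n=\mathfrak g_{>0}$ and neutral fields $\varphi_a=\mu(u_a)$ for $u_a\in\mathfrak g_{1/2}$. Add spectator fields $\bar\varphi_a$ with the opposite operator products. The combinations $(\varphi_a+\bar\varphi_a)/2$ and $(\varphi_a-\bar\varphi_a)/2$ span complementary Lagrangian subspaces, so they can serve as $\gamma_a$ and $\ell_a$. Thus
$$H(\mathfrak g_{\ge1},f)\cong H_f(V)\otimes\Phi(\mathfrak g_{1/2})\qquad\text{for }x=h/2. \tag{5}$$

• The second tool is the **field-dependent gauge transformation**. Let $B$ be a vertex algebra with a weight valued in $\frac12\mathbb Z_{\ge0}$, and let $y\in B$ have weight one. Let $\mathcal D$ be $\mathcal D(Y)$ or $\mathcal D(U)$, and let $\phi$ be a function of the same parity as $y$. On $B\otimes\mathcal D$ there is a derivation
$$(\phi y)_{(0)}=\phi(\gamma_0)\,y_{(0)}+\mathcal N .$$
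Each term of $\mathcal N$ either removes a $\beta$, or keeps the number of $\beta$'s and lowers the weight in $B$. So $\mathcal N$ strictly lowers a well-ordered filtration that the first term preserves. If $y_{(0)}$ is locally nilpotent, so is $(\phi y)_{(0)}$, and its exponential is an automorphism.

Suppose instead that $y$ is even, that $y_{(0)}y=0$, that $y_{(0)}$ is diagonalisable with integer eigenvalues, and that $\phi$ is invertible. Adjoin $\log\phi$ and form $\mathcal N$ with $\log\phi$ in place of $\phi$. This $\mathcal N$ involves only derivatives of $\log\phi$ and commutes with the first term. I claim that
$$\phi(\gamma_0)^{y_{(0)}}\exp\mathcal N \tag{6}$$
is an automorphism of $B\otimes\mathcal D$. For formal $t$, the operator $\exp t(y\log\phi)_{(0)}$ respects all products. Products in $\mathcal D$ are bidifferential in the coefficient functions. On eigenvectors of $y_{(0)}$ with eigenvalues $p$ and $q$, the statement is therefore $\phi^{t(p+q)}$ times an identity polynomial in $t$. Setting $t=1$ proves the claim.

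Both kinds of automorphism are linear over functions of $\gamma_0$. Consider a $y_{(0)}$-stable subspace of $B$ killed by all $y_{(n)}$ with $n>0$. On functions with values in it $\mathcal N$ vanishes, so the automorphisms act pointwise, as $\exp(\phi y_{(0)})$ and $\phi^{y_{(0)}}$.

Call a group-valued function *elementary* if it is a finite product of factors $\exp(\phi y)$, with $y$ nilpotent, and $\lambda(\phi)$, with $\lambda$ a cocharacter. Let $G$ be a connected reductive group. After refining $U$, every map from $U$ to an orbit $G\cdot o$ equals $g\cdot o$ with $g$ elementary. Indeed, the map lifts to $G$ over the algebraic closure of $\mathbb C(U)$, where $G$ is generated by root subgroups and a split torus. The finitely many coefficients lie in a finite Galois extension of $\mathbb C(\gamma)$.

Now take $\mathfrak m=\mathfrak g_{\ge1}$ and $B=V\otimes\Lambda(\mathfrak m)$. For $y\in\mathfrak g_0$, let $\hat y$ be the current $y$ plus the ghost bilinear that generates its action on $b$ and $c$. Invariance gives $\hat y_{(0)}Q_{\rm st}=0$. The state $\hat y_{(1)}Q_{\rm st}$ has $L=0$, ghost number one and degree zero, so it vanishes. Higher modes kill $Q_{\rm st}$, and positive modes kill $c^I$, because $L\ge0$. The automorphisms thus fix $Q_{\rm st}$ and rotate $\mu$ pointwise. For $\mathfrak g_{-1}$-valued $\mu$, and elementary $g$ built from $\mathfrak g_0$, this gives
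$$H(\mathfrak m,\mu;\mathcal D)\cong H(\mathfrak m,g\mu;\mathcal D). \tag{7}$$

• The third tool is the **cancellation of free fields**. Let $W$ be strongly generated by finitely many fields, homogeneous for two weights, with $\Delta>0$ and $\delta\in\{1,\frac32,2,\dots\}$. Let $\Phi(X)$ and $\Phi(P)$ have generators with $0<\Delta<1$. Put $\delta=\frac12$ on $P$. On $\mathcal D(U)$ let both weights be 0 on functions and 1 on $\beta$. Consider a homomorphism preserving $\Delta$,
$$\rho:\Phi(X)\to W\otimes\Phi(P)\otimes\mathcal D(U).$$
*After refining $U$, an $R$-linear automorphism of the target, preserving $\Delta$, turns $\rho$ into the map induced by an isometric inclusion $X\subset P$.* The commutant of the image is then $W\otimes\Phi(X^\perp)\otimes\mathcal D(U)$.

For $q\in X$ write $\rho(q)=\sum_{n\ge1}\rho_n(q)$, where $\rho_n$ has $\delta=n/2$. There is no term with $n=0$, since it would have $\Delta=0$. Consider the relation
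$$\rho(p)_{(0)}\rho(q)=\langle p,q\rangle . \tag{8}$$
Its lowest part says that $\rho_1:X\to R\otimes P$ is a family of graded isometric embeddings. By Witt's theorem, such embeddings form one orbit of the group of even graded isometries of $P$. This group is reductive, and its Lie algebra acts through bilinear currents with $\Delta=\delta=1$. Since $U$ is connected, it maps into one orbit of the identity component. An elementary gauge transformation therefore makes $\rho_1$ constant.

So assume that $X\subset P$ and $\rho(q)=q+\rho_n(q)+\cdots$ with $n\ge2$. A state with $\Delta<1$ contains no derivatives of generators and no $\beta$ from $\mathcal D(U)$. It is a polynomial in $X$ with coefficients in $R\otimes W\otimes\Phi(X^\perp)$. On such polynomials $p_{(0)}$ acts as a derivative $\partial_p$, and higher modes of $p$ act as zero. The part of (8) with $\delta=(n-1)/2$ reads
$$\partial_p\rho_n(q)=(-1)^{|p||q|}\partial_q\rho_n(p).$$
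The Poincaré lemma gives an even polynomial $D$ with $\partial_qD=\rho_n(q)$, $\Delta(D)=1$ and $\delta(D)=(n+1)/2$.

The derivation $D_{(0)}$ is $R$-linear, preserves $\Delta$ and raises $\delta$. It is locally nilpotent, because $\delta$ is bounded by a fixed multiple of $\Delta$. Since $D_{(0)}q=-\rho_n(q)$, the automorphism $\exp D_{(0)}$ removes $\rho_n$ and otherwise changes only higher terms. The same bound on $\delta$ ends the process after finitely many steps, which proves the claim. When $U$ is a point, all choices can also be made to respect any further charge grading that $\rho$ preserves.

• Next I **move the grading** from $h/2$ to $x$. By the graded Jacobson–Morozov theorem, choose the triple with $h\in\mathfrak g_0$ and $e\in\mathfrak g_1$. Then $\zeta=x-h/2$ commutes with the triple. Call its eigenvalues *charges*, and mark the parts of positive and negative charge by superscripts $\pm$. Put
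$$x_t=h/2+t\zeta,\qquad 0\le t\le1 .$$
In this step, subscripts on $\mathfrak g$ refer to $x_t$, and $\Delta_t$ is the corresponding weight.

The degrees on $\mathfrak g^f$ are at most 0 for $t=0$ and at most 1 for $t=1$. So $\mathfrak g^f_{\ge1}=0$ for $t<1$, and $\mathfrak g^f_1$ has positive charges at $t=1$. The dual space $\mathfrak g^e_{-1}$ accordingly vanishes for $t<1$ and has negative charges at $t=1$. Define
$$\mathfrak m_t=\mathfrak g_{\ge1},\qquad S_t=f+\mathfrak g^e_{-1},\qquad A_t=H(\mathfrak m_t,\mu;\mathcal D(S_t)),$$
where $\mu$ is the inclusion of $S_t$ in $\mathfrak g_{-1}$. Let $P_t$ be the part of $\mathfrak g/\mathfrak g^f$ with degrees strictly between 0 and 1. It carries the non-degenerate form $(f|[u,v])$, and a vector of degree $j$ is given weight $1-j$. For $V=V^k(\mathfrak g)$, I claim that
$$A_t\cong W^k(f)\otimes\Phi(P_t), \tag{9}$$
preserving weights and charges.

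For $t=0$ this is (5). Both sides change only at the finitely many $t$ for which $\mathfrak g_1$ contains a vector of non-zero charge. At such a $t>0$ one has $\mathfrak m_t=\mathfrak m_{t-\epsilon}\oplus\mathfrak g_1^+$ for small $\epsilon$. By (4),
$$A_{t-\epsilon}\cong H\Bigl(\mathfrak m_t,\ f+\sum\gamma_av^a;\ \mathcal D(\mathfrak g_{-1}^-)\Bigr).$$
Here $v^a$ is a homogeneous basis adapted to
$$\mathfrak g^-_{-1}=Y\oplus\mathfrak g^e_{-1},\qquad Y=[f,\mathfrak g_0^-].$$
The field $\gamma_a$ has $\Delta_t=0$ and charge opposite to that of $v^a$.

Remove the $Y$-components of $\mu$ by (7), starting with the charge closest to zero. A term $\phi\,[f,y]$ is cancelled by $\exp(\phi y)$. All other changes occur in components of more negative charge. A change in a component of charge $-q$ is then a polynomial in coordinates of charge less than $q$. After finitely many steps,
$$\mu=f+\sum_{v^i\in\mathfrak g^e_{-1}}(\gamma_i+p_i)v^i,$$
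where $p_i$ involves only coordinates of smaller charge than $\gamma_i$. Each derivation $(p_i\beta^i)_{(0)}$ is nilpotent on generators, and its exponential shifts $\gamma_i$ by $\pm p_i$. These shifts remove the $p_i$ in order of increasing charge. The fields of $\mathcal D(Y)$ are now absent from $Q$, which proves the first of the isomorphisms
$$A_{t-\epsilon}\cong A_t\otimes\mathcal D([f,\mathfrak g_0^-]),\qquad A_{t+\epsilon}\cong A_t\otimes\mathcal D([f,\mathfrak g_0^+]). \tag{10}$$
The second, for $t<1$, follows in the same way with charges reversed.

The spaces $P_t$ jump by the same amounts. The vectors that leave the interval $(0,1)$ as $t-\epsilon$ increases to $t$ span $(\mathfrak g/\mathfrak g^f)_1^+\cong Y^*$ and $(\mathfrak g/\mathfrak g^f)_0^-\cong Y$. Hence $\Phi(P_{t-\epsilon})\cong\Phi(P_t)\otimes\mathcal D(Y)$, and similarly for $t+\epsilon$.

Thus (9) at $t$ implies (9) at $t+\epsilon$. To pass from $t-\epsilon$ to $t$, cancel $\mathcal D(Y)$, taking $U$ to be a point, $\Delta=\Delta_{t-\epsilon}$, and $\delta$ the usual dimension on $W^k(f)$. The generators of $\mathcal D(Y)$ have weights $\epsilon q$ and $1-\epsilon q$ with $q>0$, so the hypotheses hold. The orthogonal complement that remains has the same graded dimension as $P_t$, and is therefore isometric to it. This proves (9).

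• The **embedding** can now be assembled. Apply (9) at $t=1$ to both $f$ and $f'$. With $\mathfrak m=\mathfrak m_1$ and $S=S_1\cong\mathbb C^r$, it gives
$$A=H(\mathfrak m,\mu;\mathcal D(S))\cong W^k(f)\otimes\Phi(P_1),\qquad A'=H(\mathfrak m,f')\cong W^k(f')\otimes\Phi(P_1').$$

Let $G_0$ be the connected reductive group of automorphisms generated by the even part of $\mathfrak g_0$. The condition $\mathfrak g_1^{f'}=0$ means that $[\mathfrak g_0,f']=\mathfrak g_{-1}$, so $G_0f'$ is open in the even part of $\mathfrak g_{-1}$. Since $\mathfrak g_{-1}=[\mathfrak g_0,f]\oplus\mathfrak g^e_{-1}$, the set $G_0S$ is dense there. A non-empty open subset of $S$ therefore lies in $G_0f'$, and on a suitable $U$ one has $\mu=gf'$ with $g$ elementary.

The differential contains no $\beta$, so it is $R$-linear, and $R$ is flat over $\mathbb C[\gamma_0]$. Together with (7), this yields the main identity
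$$R\otimes_{\mathbb C[\gamma_0]}A\ =\ H(\mathfrak m,\mu;\mathcal D(U))\ \cong\ A'\otimes\mathcal D(U). \tag{11}$$

Let $E_i$ be the class of $\gamma_i$ in $A$. It has $\Delta=0$, so it lies in $W^k(f)$. The generators of $W^k(f')$ have $\Delta>0$ by (1), so $\Phi(P_1)$ can be cancelled from (11). This gives $\iota$ and the bijection (3), with $P$ the orthogonal complement of $P_1$ in $P_1'$.

The maps $\operatorname{ad}f$ on $\mathfrak g_j$ and on $\mathfrak g_{1-j}$ are transposes of each other. By (1), the ranks for $f$ and $f'$ outside $0<j<1$ differ only at $j=0$ and $j=1$, by $r$ in each case. This gives the stated dimension of $P$.

For injectivity, note that the $\Delta=0$ part of $W^k(f)$ is a polynomial ring in $r$ even generators of positive charge. The $E_i$ have the same charges, and they are algebraically independent because $\iota(E_i)=\gamma_i$. Comparing dimensions in each charge shows that they generate this ring. By free generation, the associated graded algebra of $W^k(f)$ for Li's filtration is free commutative, and $p(E_{(-1)})$ acts on it as multiplication by $p(E)$. So $W^k(f)$ is torsion-free over $\mathbb C[E]$, and it injects into the left-hand side of (3).

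Finally, let $r=1$ and $S=\{f+\gamma v\}$. A multiple $-m\zeta$, with $m>0$, generates a cocharacter $\lambda$ such that
$$f+s^Nv=\lambda(s)(f+v).$$
So one may take $f'=f+v$, $U=\mathbb C^\times$ and $\gamma=s^N$, where $s$ has charge $1/m$. The gauge transformation is a single factor (6). It multiplies a state whose charge in $V\otimes\Lambda(\mathfrak m)$ is $p$ by $s^{mp}$, while $\exp\mathcal N$ preserves the charges of both tensor factors. The total charge thus becomes the charge in $\mathcal D(U)$.

A vector $q\in P_1$ of charge $p$ therefore has $\rho_1(q)=s^{mp}\tilde q$ with $\tilde q$ constant. The map $q\mapsto\tilde q$ is isometric, because the form pairs opposite charges. One cocharacter of the isometry group, evaluated at $s$, now makes $\rho_1$ constant. No refinement of $U$ is needed, and the theorem is proved.

• The **energy-momentum tensors** match, as they do in [1]. First observe that $\iota(W^k(f))$ and the functions generate the target. Indeed, $\phi_{(-1)}-\phi(\gamma_0)$ is an $R$-linear combination of products of modes of the $\gamma$'s, each of which removes a $\beta$. By induction on the number of $\beta$'s, the generated subalgebra is an $R$-module, and (3) applies.

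A derivation that kills the $\gamma_i$ sends functions to states without $\beta$'s. It is then an ordinary derivation of $R$ over $\mathbb C[\gamma]$, and vanishes on $R$ because $U$ is unramified. Hence a derivation that kills the image of $\iota$ is zero.

For $k\ne-h^\vee$, let $\omega$ be the Virasoro field of $W^k(f)$, twisted by the current of $\zeta$ so that $\omega_{(1)}=\Delta$. Apply the last remark to $\iota(\omega)_{(0)}-\partial$ and then to $\iota(\omega)_{(1)}-\Delta$. It follows that $\iota(\omega)$ is an energy-momentum tensor for the whole target.

### Applications to W-algebras and their simple quotients

• For the **minimal reduction**, take $f=0$ and a minimal grading. Its degrees lie between $-1$ and $1$, and $\mathfrak g_{\pm1}$ are even lines. Condition (1) holds with $r=1$ and $f'=f_\theta$, so
$$V^k(\mathfrak g)\hookrightarrow W^k(f_\theta)\otimes\Phi(\mathfrak g_{1/2})\otimes\Pi$$
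for every $\mathfrak g$ and $k$. For $sl(2)$ and $osp(1|2)$ this is the field content of [1], with the ghosts removed as in [2]. The formula applies equally to $E_8$, $D(2,1;\alpha)$, $F(4)$ and $G(3)$.

• For **$sl(m|n)$ with $m\ne n$**, including $n=0$, even nilpotent orbits are pairs of partitions. The closure order is generated by the moves
$$(a,b)\to(a+1,b-1),\qquad a\ge b\ge1,$$
applied to two Jordan blocks of the same parity.

Let the two blocks of $f$ have cyclic vectors $w$ and $w'$, of lengths $a$ and $b$. Give $w$ degree $-\frac12$, give $w'$ degree $\frac12$, and give all other cyclic vectors degree 0. Let $f$ lower degrees by one. This defines $x$, after subtracting a scalar to make it supertraceless.

An operator commuting with $f$ is determined by its values on the cyclic vectors. If it has degree at least 1, it can only send the cyclic vector of degree $-\frac12$ to the one of degree $\frac12$. This is possible exactly when the first block is at least as long as the second. Hence $\mathfrak g^f_{>1}=0$, and $\mathfrak g^f_1$ is an even line.

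Let $f'$ be $f$ plus the matrix unit $w'\mapsto w$. Its two new blocks start at $w'$, with length $a+1$, and at $fw'$, with length $b-1$. The block starting in degree $-\frac12$ is now shorter or absent, so $\mathfrak g^{f'}_{\ge1}=0$. Composing the resulting embeddings proves the following.

*If $f$ lies in the closure of the orbit of $f'$ in $sl(m|n)$, then for every $k$*
$$W^k(f)\hookrightarrow W^k(f')\otimes\Phi(P)\otimes\Pi^{\otimes l},$$
*where $l$ is the number of moves and $\dim P=\dim\mathfrak g^f-\dim\mathfrak g^{f'}-(2l|0)$.*

• For an **arbitrary simple Lie algebra**, suppose that $f$ is not distinguished. Then some $\zeta\ne0$ with rational eigenvalues commutes with its triple. Since $\mathfrak g$ is generated from $\mathfrak g^f$ by $\operatorname{ad}e$, some vector in $\mathfrak g^f$ has positive charge. Rescale $\zeta$ so that the largest eigenvalue of $x=h/2+\zeta$ on $\mathfrak g^f$ is 1.

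The group $G_0$ has a dense orbit in $\mathfrak g_{-1}$ [21]. For $f'$ in this orbit, $\mathfrak g_1^{f'}=0$. Injectivity on $\mathfrak g_{>1}$ is an open invariant condition satisfied by $\operatorname{ad}f$, so $\operatorname{ad}f'$ satisfies it too. Thus (1) holds with $r\ge1$, and the orbit of $f'$ is strictly larger. Iteration gives the following.

*For every simple Lie algebra and every nilpotent $f$, there is a distinguished nilpotent $f'$ such that, at every level, $W^k(f)$ embeds in $W^k(f')$ tensored with localised $\beta\gamma$ systems of total rank $\frac12(\dim\mathfrak g^f-\dim\mathfrak g^{f'})$.*

In **$so(N)$ and $sp(N)$** many steps have $r=1$, and so need only $\Pi$ and ordinary $\beta\gamma$ pairs. Call a part $a$ *paired* if it is even for $so(N)$, or odd for $sp(N)$. In each of the following moves the remaining parts are unchanged.

| Move | Condition | $c$ |
|---|---|---|
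| $(a,a)\to(a+1,a-1)$ | $a$ paired | $\frac12$ |
| $(a,a,a,a)\to(a+1,a+1,a-1,a-1)$ | $a$ not paired | $\frac12$ |
| $(a,a)\to(a+2,a-2)$ | $a\ge2$ not paired, no other part equal to $a$ | $1$ |

To check these, split the chosen blocks into dual isotropic $sl(2)$-modules $M_\pm$. Let $\zeta=\pm c$ on $M_\pm$ and $\zeta=0$ on the rest, $M_0$. The degree of a vector in $\mathfrak g^f$ is its charge minus its spin. The part of $\mathfrak g$ of charge $2c$ is $\Lambda^2M_+$ or $S^2M_+$, and the part of charge $c$ is $M_+\otimes M_0$.

In the first two rows, the part of charge 1 contains exactly one singlet. In the third row, the part of charge 2 has lowest spin 1, occurring once, and the part of charge 1 has no singlet. So $\mathfrak g^f_{>1}=0$ and $r=1$. The element $f'=f+v$ differs from $f$ only on $M_+\oplus M_-$, where it is generic of degree $-1$. On this subspace $x$ has the eigenvalues of the Dynkin element of the new partition, which identifies the orbit of $f'$.

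• To pass to **simple quotients** $W_k(f)$, let $k\ne-h^\vee$, so that each W-algebra has a unique maximal ideal. Under condition (1) there is a dichotomy.

*If the $E_i$ are algebraically independent in $W_k(f)$, then (2) and (3) hold with $W_k(f)$ and $W_k(f')$ in place of the universal algebras. Otherwise $R\otimes_{\mathbb C[E]}W_k(f)=0$, and $\iota$ does not descend.* For $r=1$, the criterion is that $E$ is not nilpotent.

Let $\mathcal T$ be the target of (2), and put $F=\Phi(P)\otimes\mathcal D(U)$. Annihilation modes reduce any non-zero state of $F$ to a non-zero function, and $R$ has no proper non-zero ideal stable under all derivatives. So $F$ is simple, with scalar endomorphisms. By the density theorem, ideals of any $B\otimes F$ have the form $J\otimes F$. In particular, $\mathcal T$ has a unique maximal ideal $I$, with quotient $W_k(f')\otimes F$.

Let $M$ be the maximal ideal of $W^k(f)$. The subspace $R\otimes M\subset\mathcal T$ is stable under the modes of functions. A mode of $\iota(w)$ is a differential operator in $\gamma_0$, and its iterated commutators with the $\gamma_0$'s preserve $\iota(M)$. By the Leibniz rule it preserves $R\otimes M$. These fields generate $\mathcal T$, so $R\otimes M$ is an ideal.

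The deck group of $U$ acts on the middle term of (11) by automorphisms that fix $A$. It therefore acts on $\mathcal T=R\otimes W^k(f)$ through $R$, and it preserves $I$ by uniqueness. Galois descent and clearing denominators give
$$I=R\otimes\bigl(I\cap W^k(f)\bigr)\subset R\otimes M .$$
Thus $R\otimes M$ is $I$ or $\mathcal T$. In the first case the simple algebra $W_k(f)$ embeds in $\mathcal T/I$, so the $E_i$ remain independent. Conversely, if they remain independent, the $\Delta=0$ part of $R\otimes W_k(f)$ is $R\neq0$, which excludes the second case. This proves the dichotomy.

• The **Kac–Roan–Wakimoto conjecture** [11] predicts that $H_f(L_k)$ is zero or simple, where $L_k$ is the simple current algebra. Arakawa proved this for minimal nilpotents, and obtained irreducibility theorems for Lie algebras that include type $A$ [22]. The dichotomy gives the following.

*Let $k\ne-h^\vee$, and suppose that $f$ is reached from 0 by steps satisfying (1). Then $H_f(L_k)$ is either zero or $W_k(f)$, with no cohomology in other ghost numbers. In particular, this holds for every even nilpotent element of $sl(m|n)$, $m\ne n$.*

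Consider the property that the map on total cohomology induced by $V^k(\mathfrak g)\to L_k$ is onto, with zero or simple image. It holds for $f=0$. The isomorphisms (5), (10) and (11) hold for every $V$ and are natural in $V$, since none of them uses cancellation. Tensoring with free fields does not affect the property. So (5) and (10) transfer it between $H_f$ and $A$, and between $H_{f'}$ and $A'$.

If $A$ has the property, then $A(L_k)$ is zero or $W_k(f)\otimes\Phi(P_1)$. By the dichotomy, $R\otimes A(L_k)$ is a zero or simple quotient of $R\otimes A(V^k(\mathfrak g))$. Identity (11) passes the property to $A'$, which completes the induction.

• Lastly, there is an **obstruction for some distinguished orbits**. *Let $f$ be subregular in type $C_n$ $(n\ge3)$, $D_n$ $(n\ge4)$, $E$, $F$ or $G$. At no level is there an embedding (2), with $r\ge1$, that has the $\gamma_i$ in its image and satisfies (3).*

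Suppose there is one. The operator $E_{1(0)}$ is locally nilpotent, since $\gamma_{1(0)}$ removes a $\beta$. Zhu's $C_2$ quotient of $W^k(f)$ is the Poisson algebra $\mathcal O$ of functions on the Slodowy slice [19]. So $D=\{E_1,\cdot\}$ is a locally nilpotent derivation of $\mathcal O$, and it kills the basic invariants $p_1,\dots,p_\ell$ of $\mathfrak g$.

Every term of $\phi_{(-1)}-\phi(\gamma_0)$ contains a creation mode $\gamma_{-n}$ with $n>0$. By (3), the $C_2$ quotient of the target is therefore spanned over $R$ by the image of $\mathcal O$. Since $\gamma_1$ commutes with $R$ but not with $\beta^1$, it follows that $D\ne0$.

The $p_i$ form a regular sequence in $\mathcal O$ and cut out a Kleinian singularity $\Sigma$ of type $D$ or $E$ [23]. Take the leading term of $D$ for the filtration by powers of $(p_1,\dots,p_\ell)$. It is a non-zero locally nilpotent derivation of $\mathbb C[\Sigma][p_1,\dots,p_\ell]$ that kills the $p_i$. Giving the $p_i$ generic values produces a non-trivial additive group action on $\Sigma$, and hence an open cylinder in $\Sigma$. A normal affine surface containing a cylinder has only cyclic quotient singularities [24]. This is a contradiction.

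Thus localisation inverts a reduction of every non-distinguished W-algebra of a simple Lie algebra, while the closure order alone does not guarantee such an inversion. Whether these subregular algebras admit embeddings (2) without property (3) is left open.
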